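\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\B}{\widetilde B}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title[Quantum Laurent positivity]{Quantum Laurent positivity for almost all\\ skew-symmetrizable exchange matrices}
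\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the positivity conjecture for the quantum cluster algebras of Berenstein and Zelevinsky for almost all exchange matrices, in every rank and for every skew-symmetrizer. The hypothesis consists of explicit inequalities on the initial matrix, and the conclusion holds for all cluster monomials in all seeds. The proof realizes cluster monomials as characters of finite dimensional modules and mutates the modules with the help of free fermions. The conjecture for arbitrary exchange matrices is not settled.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting}
Quantum cluster algebras were defined by Berenstein and Zelevinsky \cite{BZ} as deformations of the cluster algebras of Fomin and Zelevinsky \cite{FZ}. By the quantum Laurent phenomenon, each cluster variable is a linear combination of the normalized Laurent monomials of any seed, with coefficients in $\Z[q^{\pm1/2}]$. The \emph{quantum positivity conjecture} asserts that the coefficients lie in $\Z_{\geq 0}[q^{\pm 1/2}]$. At $q=1$ this is a theorem of Lee and Schiffler \cite{LS} for skew-symmetric exchange matrices, and of Gross, Hacking, Keel and Kontsevich \cite{GHKK} for skew-symmetrizable ones. Results in the quantum setting include the following:
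\begin{enumerate}
\item Davison \cite{D} proved the conjecture for all skew-symmetric matrices. The acyclic skew-symmetric case is due to Kimura and Qin \cite{KQ}.
\item Rupel \cite{R} treated rank two, and Huang \cite{H} treated unpunctured orbifolds.
\item Tang \cite{T} treated rank three. He relies on positivity for mutation-acyclic matrices of any rank, which he quotes from a manuscript that was not publicly available.
\end{enumerate}
The method of \cite{GHKK} was quantized by Davison and Mandel \cite{DM} in the skew-symmetric case. It establishes positivity for a whole basis. For skew-symmetrizable matrices this strategy meets an obstacle already in rank two, where quantum greedy elements can have negative coefficients \cite{LLRZ}.

\subsection{Results}
Let $B=(b_{ij})$ be the $n\times n$ principal part of the exchange matrix of a quantum seed. Let $D=\operatorname{diag}(d_1,\dots,d_n)$ be its skew-symmetrizer, so $d_ib_{ij}=-d_jb_{ji}$, and set
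\[
L:=\lcm(d_1,\dots,d_n).
\]
We write $i\to j$ if $b_{ij}>0$. The frozen part of the exchange matrix and the compatible quantization are arbitrary throughout.

\begin{thmintro}\label{thmA}
Assume that
\begin{enumerate}
\item[(i)] $d_i|b_{ij}|\geq 3L$ for all $i\neq j$, and
\item[(ii)] $b_{ik}b_{kj}\geq 3|b_{ij}|$ whenever $i\to k\to j\to i$.
\end{enumerate}
Then the expansion of every quantum cluster monomial in every seed has coefficients in $\Z_{\geq0}[q^{\pm1/2}]$.

For fixed $D$, among the integer matrices $B$ with $DB$ skew-symmetric and $\max|b_{ij}|\leq h$, the proportion that satisfy {\rm(i)} and {\rm(ii)} is $1-O(h^{-1}\log h)$ as $h\to\infty$.
\end{thmintro}

For instance, if $B$ has no zero entries off the diagonal, then the theorem applies to $cB$ for all large integers $c$. Matrices with prescribed zero entries are covered by a weaker statement, Theorem \ref{sparse}: for any pattern of zeros, the matrices for which positivity fails within a given number of mutations lie on a hypersurface.

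Theorem \ref{thmA} is deduced in Section \ref{sec5} from a criterion for a single sequence of mutations. A \emph{splitting} of $B$ distributes each integer $d_ib_{ij}$ over the $L$-th roots of unity, and it is \emph{coherent} if each integer is divided into parts of one sign. Splittings are mutated by convolution, see Definition \ref{split}.

\begin{thmintro}\label{thmB}
Let $\Sigma_0,\dots,\Sigma_l$ be quantum seeds, each obtained from the previous one by a mutation. Assume that the exchange matrix of $\Sigma_0$ has a coherent splitting that stays coherent under these mutations. Then every quantum cluster monomial of $\Sigma_0$ has coefficients in $\Z_{\geq0}[q^{\pm1/2}]$ in the seed $\Sigma_l$.
\end{thmintro}

The proof of Theorem \ref{thmB} occupies Sections \ref{sec3} and \ref{sec4}.
\medskip

\noindent\textbf{Remark.}

(1) If $B$ satisfies (i), (ii) and is not acyclic, then no matrix in its mutation class is acyclic, see the end of Section \ref{5.1}. Such matrices have density $1-n!/2^{n(n-1)/2}$. So in large rank nearly all matrices in Theorem \ref{thmA} lie outside the mutation-acyclic case.

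(2) A splitting that stays coherent is an unfolding in the sense of \cite{FST} with a cyclic symmetry. Theorem \ref{thmB} is not obtained by applying \cite{D} to the unfolded quiver, because identifying the variables in an orbit does not respect their commutation relations in general.

(3) The relations that define our modules are modeled on the shifted quiver Yangians of Li, Yamazaki and Galakhov \cite{LY,GLY}. The mutation of modules is a form of odd reflection; for the link between odd reflections and quiver mutation see Bao \cite{Bao}. Encoding a symmetrizer by variables $z_i=t^{d_i}$ follows Nakajima and Weekes \cite{NW}. The growth estimates in Section \ref{5.1} adapt Warkentin's argument for forks \cite{W}.

(4) We do not prove the conjecture in full. Example \ref{ex} gives a sequence of mutations in rank four to which Theorem \ref{thmB} does not apply.

\subsection*{Notation}
We put $v:=q^{1/2}$ and $[a]_+:=\max(a,0)$. The group of complex $d$-th roots of unity is $\mu_d$. The coefficient of $z^{-1}$ in $a(z)$ is $\Res a$, and $\{x,y\}:=xy+yx$.

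\section{Preliminaries on quantum seeds and free fermions}\label{sec2}
This section collects the formulas for quantum mutation and for the fermionic Fock space that are used below.

\subsection{Quantum seeds}
A quantum seed \cite{BZ} consists of an $N\times n$ integer matrix $\B=(b_{ij})$ and elements $X^m$, $m\in\Z^N$, of a skew field, which are linearly independent over $\Z[v^{\pm1}]$. They satisfy $X^mX^{m'}=v^{m^T\Lambda m'}X^{m+m'}$ for a skew-symmetric integer matrix $\Lambda$ with $\B^T\Lambda=(D\;\,0)$. This forces the columns $\beta_1,\dots,\beta_n$ of $\B$ to be linearly independent. The cluster monomials of the seed are the $X^m$ with $m_1,\dots,m_n\geq0$.

Fix $1\leq k\leq n$ and mark the seed mutated at $k$ by a prime. Define a linear involution $E$ of $\Z^N$ by
\[
(Em)_k=-m_k,\qquad (Em)_j=m_j+[-b_{jk}]_+m_k\quad(j\neq k).
\]
It fixes $\beta_k$, and matrix mutation takes the form
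\begin{equation}\label{beta}
\beta'_k=-\beta_k,\qquad \beta'_j=E(\beta_j+[b_{kj}]_+\beta_k)\quad(j\neq k).
\end{equation}
Put $Y^m:=(X')^{Em}$. Let $y$ denote the shift of exponents by $\beta_k$, applied to linear combinations of the $X^m$ or of the $Y^m$, and let
\[
P_r(y):=\prod_{s=0}^{r-1}\big(1+v^{d_k(2s+1-r)}y\big).
\]
The mutation formula of \cite[Sect.~4]{BZ}, applied in both directions, reads
\begin{equation}\label{BZ}
Y^m=P_{-m_k}(y)X^m\quad\text{if }m_k\leq0,\qquad X^m=P_{m_k}(y)Y^m\quad\text{if }m_k\geq0.
\end{equation}

\subsection{The Fock space}
Let $\F$ be the complex vector space with basis the wedges $z^{i_1}\wedge z^{i_2}\wedge\cdots$, $i_1<i_2<\cdots$, in which all large integers occur. For a basis vector, let $A$ be the set of negative exponents that occur and $A'$ the set of non-negative exponents that do not. Its \emph{charge} and \emph{energy} are
\[
C:=|A|-|A'|,\qquad \En:=\sum_{i\in A}(2i+1)-\sum_{i\in A'}(2i+1)\leq -C^2.
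\]
We regard $\F$ as a superspace with parity $C\bmod 2$.

For $a\in\CC[z^{\pm1}]$ let $\ep(a)$ be the wedge product with $a$ on the left, and $\iota(a)$ the contraction with the functional $b\mapsto\Res ab$. Then
\[
\{\ep(a),\iota(b)\}=\Res ab,\qquad \{\ep(a),\ep(b)\}=\{\iota(a),\iota(b)\}=0.
\]
For $r\neq0$ let $J_r$ be the derivation of wedges induced by $z^i\mapsto z^{i+r}$. Let $U$ be the operator that raises all exponents by one. The operators $\ep(z^r)$, $\iota(z^r)$, $J_r$ and $U^r$ change $(C,\En)$ by
\begin{equation}\label{CE}
(1,2r+1),\quad(-1,2r+1),\quad(0,2r)\quad\text{and}\quad(-r,2rC-r^2),
\end{equation}
respectively. Define
\[
\Gamma(t):=U\exp\Big(-\sum_{r>0}\frac{t^r}{r}J_{-r}\Big),\qquad
G(t):=t^C\exp\Big(-\sum_{r>0}\frac{t^{-r}}{r}J_r\Big).
\]
The $\Gamma(t)$ are odd and commute with each other. The $G(t)$ are even, commute with each other, and send each vector to a Laurent polynomial in $t$. From $[J_r,\ep(a)]=\ep(z^ra)$, $[J_r,\iota(a)]=-\iota(z^ra)$ and $[J_r,J_s]=r\delta_{r,-s}$ one obtains
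\begin{align}
\Gamma(t)\ep(a)&=-\ep\big((t-z)a\big)\Gamma(t), & \Gamma(t)\iota(a)&=-\iota\big((t-z)^{-1}a\big)\Gamma(t),\label{Ga}\\
G(t)\ep(a)&=\ep\big((t-z)a\big)G(t), & G(t)\iota(a)&=\iota\big((t-z)^{-1}a\big)G(t),\label{G}\\
G(s)\Gamma(t)&=(s-t)^{-1}\Gamma(t)G(s).\label{GGa}
\end{align}
The expansions are in powers of $t$ in \eqref{Ga} and \eqref{GGa}, and in powers of $t^{-1}$ in \eqref{G}. In this notation the boson--fermion correspondence \cite[Lecture 5]{KR} states that
\begin{equation}\label{BF}
\iota_t:=\sum_{i\in\Z}t^i\iota(z^{-i-1})=\Gamma(t)G(t)^{-1},\qquad
\ep_t:=\sum_{i\in\Z}t^i\ep(z^{-i-1})=\Gamma(t)^{-1}G(t).
\end{equation}

\section{Splittings, kernels and modules}\label{sec3}
In this section we pass from splittings to families of rational functions, and attach a category of modules to each family.

\subsection{Splittings and kernels}
\begin{definition}\label{split}
A \emph{splitting} of $B$ is a family of functions $a_{ij}:\mu_L\to\Z$ with $a_{ii}=0$, such that $a_{ij}$ is invariant under translation by $\mu_{d_i}$ and $\mu_{d_j}$, and
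\[
a_{ji}(\xi)=-a_{ij}(\xi^{-1}),\qquad\sum_{\xi\in\mu_L}a_{ij}(\xi)=d_ib_{ij}.
\]
It is \emph{coherent} if $a_{ij}\geq0$ whenever $b_{ij}\geq0$. Its \emph{mutation} at $k$ is
\[
a'_{ij}:=\begin{cases}
-a_{ij}&\text{if }k\in\{i,j\},\\
a_{ij}+d_k^{-1}a_{ik}*a_{kj}&\text{if }b_{ik},b_{kj}>0,\\
a_{ij}-d_k^{-1}a_{ik}*a_{kj}&\text{if }b_{ik},b_{kj}<0,\\
a_{ij}&\text{otherwise},
\end{cases}
\]
where $(a*b)(\xi):=\sum_{\xi_1\xi_2=\xi}a(\xi_1)b(\xi_2)$.
\end{definition}

The convolution $a_{ik}*a_{kj}$ is divisible by $d_k$, since both factors are $\mu_{d_k}$-invariant. Thus $a'$ is a splitting of $B'$. Mutating twice at $k$ gives back $a$.

Call $Q\in\CC[z,w]$ an \emph{$(i,j)$-form} if it is homogeneous for $\deg z=d_i$, $\deg w=d_j$, and is divisible neither by $z$ nor by $w$.

\begin{definition}
A \emph{kernel} for $B$ is a family $\zeta_{ij}\in\CC(z,w)$, $1\leq i,j\leq n$, with $\zeta_{ii}=1$ and $\zeta_{ij}(z,w)\zeta_{ji}(w,z)=1$, such that $\zeta_{ij}$ is an $(i,j)$-form of degree $b_{ij}$ in $z$ whenever $b_{ij}\geq0$.
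\end{definition}

Fix a kernel and an index $k$. For $j\neq k$ put $n_j:=|b_{kj}|$, and let $\sigma_j:=1$ if $b_{jk}\geq0$ and $\sigma_j:=-1$ otherwise. Up to a constant factor,
\begin{equation}\label{Q}
\zeta_{jk}(w,z)=Q_j(z,w)^{\sigma_j},\qquad Q_j(z,w)=\prod_{c=1}^{n_j}\big(t_{j,c}(w)-z\big),
\end{equation}
where $Q_j$ is a $(k,j)$-form of degree $|b_{jk}|$ in $w$. Each root $t_{j,c}(w)$ is a nonzero multiple of $w^{d_k/d_j}$. For $i,j\neq k$ the resultant
\[
R_{ij}(x,w):=\prod_{c,c'}\big(t_{i,c}(x)-t_{j,c'}(w)\big)=\prod_{c'}Q_i\big(t_{j,c'}(w),x\big)
\]
is an $(i,j)$-form, and $R_{ji}(w,x)=(-1)^{n_in_j}R_{ij}(x,w)$. Define
\begin{equation}\label{zeta'}
\zeta'_{ij}(x,w):=\begin{cases}
\zeta_{ij}(x,w)^{-1}&\text{if }k\in\{i,j\},\\
\zeta_{ij}(x,w)R_{ij}(x,w)&\text{if }\sigma_i=1,\ \sigma_j=-1,\\
\zeta_{ij}(x,w)R_{ji}(w,x)^{-1}&\text{if }\sigma_i=-1,\ \sigma_j=1,\\
\zeta_{ij}(x,w)&\text{otherwise}.
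\end{cases}
\end{equation}

\begin{lemma}\label{lsplit}
A coherent splitting $a$ determines a kernel $\zeta$, up to constant factors, by
\begin{equation}\label{az}
\zeta_{ij}(s^{d_i},t^{d_j})=\mathrm{const}\cdot\prod_{\xi\in\mu_L}(s-\xi t)^{a_{ij}(\xi)}.
\end{equation}
If $a'$ is coherent too, then $\zeta'$ is a kernel for $B'$ and corresponds to $a'$.
\end{lemma}
\begin{proof}
Let $\ell=\lcm(d_i,d_j)$. The function $a_{ij}$ is constant on the cosets of $\mu_\ell$, so the product in \eqref{az} is a function of $s^\ell$ and $t^\ell$. Choosing the constants for $i<j$ gives a kernel.

Suppose that $b_{ik},b_{kj}>0$. The roots $t_{j,c}(t^{d_j})$ are the $(\xi t)^{d_k}$ for $\xi\in\mu_L/\mu_{d_k}$, with multiplicities $a_{kj}(\xi)$. Hence, up to a constant,
\[
R_{ij}(s^{d_i},t^{d_j})=\prod_{\xi\in\mu_L/\mu_{d_k}}\;\prod_{\xi'\in\mu_L}(s-\xi'\xi t)^{a_{ik}(\xi')a_{kj}(\xi)}.
\]
The exponents of this product are given by $d_k^{-1}a_{ik}*a_{kj}$. The case $b_{ik},b_{kj}<0$ follows by exchanging $i$ and $j$, and the other cases are immediate.
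\end{proof}

\subsection{Modules}
Let $V$ be a vector space and $e:\CC[w]\to\End V$ a linear map that kills all large powers of $w$. We encode it by the series
\[
\be(w):=\sum_{r\geq0}e(w^r)w^{-r-1}\in\End V\otimes\CC[w^{\pm1}]/\CC[w].
\]
Boldface series are always taken modulo $\CC[w]$. They can therefore be multiplied by power series in $w$.

\begin{definition}\label{module}
Let $\zeta$ be a kernel for $B$. A \emph{$\zeta$-module} is a finite dimensional space $V=\bigoplus_{m\in\Z^N,\,s\in\Z}V_{m,s}$, with linear maps $e_i,f_i:\CC[z]\to\End V$ and Laurent polynomials $\psi_i(z)\in(\End V)[z^{\pm1}]$ for $1\leq i\leq n$, subject to the following conditions.
\begin{enumerate}
\item[(M1)] The operators $e_i(z^r)$ and $f_i(z^r)$ map $V_{m,s}$ to $V_{m+\beta_i,s'}$ and $V_{m-\beta_i,s'}$, respectively, where $s'=s+d_i(2r+1+m_i)$. On $V_m:=\bigoplus_sV_{m,s}$ we have $\psi_i(z)=\sum_{r\geq0}\psi_{i,r}z^{m_i-r}$, where $\psi_{i,r}$ maps $V_{m,s}$ to $V_{m,s+2d_ir}$ and $\psi_{i,0}$ is invertible. All coefficients of $\psi_1,\dots,\psi_n$ commute.
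\item[(M2)] With $\zeta_{ij}(z,w)^{\pm1}$ expanded in powers of $w$,
\[
\psi_i(z)\be_j(w)=\zeta_{ij}(z,w)\be_j(w)\psi_i(z),\qquad
\psi_i(z)\bff_j(w)=\zeta_{ij}(z,w)^{-1}\bff_j(w)\psi_i(z).
\]
\item[(M3)] $\{e_i(a),f_j(b)\}=\delta_{ij}\Res ab\psi_i$ for $a,b\in\CC[z]$.
\end{enumerate}
We call $m$ the \emph{weight} and $s$ the \emph{degree}. The \emph{character} of $V$ is
\[
\ch V:=\sum_{m,s}\dim V_{m,s}\;v^sX^m.
\]
\end{definition}

Submodules are required to be graded by weight and degree. The character of a module is the sum of the characters of its composition factors. The next lemma shows in particular that the set of characters does not depend on the constants in \eqref{az}.

\begin{lemma}\label{lrescale}
Suppose that $V$ satisfies Definition \ref{module} with $\lambda_{ij}\zeta_{ij}$ in place of $\zeta_{ij}$, and with $e_i(a)f_j(b)+c_{ij}f_j(b)e_i(a)$ on the left side of {\rm(M3)}. Assume that the scalars satisfy
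\[
c_{ij}=c_{ji}=\pm1,\qquad\lambda_{ij}\lambda_{ji}=1,\qquad\lambda_{ii}=c_{ii}.
\]
Then $V$ becomes a $\zeta$-module after rescaling its operators on each weight space.
\end{lemma}
\begin{proof}
The $\beta_j$ are linearly independent. So there is a function $\chi:\Z^N\to\CC^\times$ with any prescribed constant ratios $\chi(m+\beta_j)/\chi(m)$. We let it act on $V_m$ by $\chi(m)$.

First take $\chi_i$ with ratios $c_{ij}$, and replace $e_i,\psi_i$ by $e_i\chi_i,\,c_{ii}\psi_i\chi_i$. Then (M3) holds and $\lambda_{ij}$ is multiplied by $c_{ij}$. In particular $\lambda_{ii}=1$ now.

Next put $x_{ij}=\lambda_{ij}^{-1}$ for $i<j$ and $x_{ij}=1$ otherwise. Take $\chi_i$ and $\chi'_i$ with ratios $x_{ij}$ and $x_{ji}^{-1}$, and replace $e_i,f_i,\psi_i$ by $e_i\chi_i,\,f_i\chi_i',\,\psi_i\chi_i\chi_i'$. This preserves (M3) and multiplies $\lambda_{ij}$ by $x_{ij}/x_{ji}=\lambda_{ij}^{-1}$.
\end{proof}

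We have imposed no relations among the $e_i$ or among the $f_i$. As for contragredient Lie algebras, the ones that we need hold automatically in simple modules.

\begin{lemma}\label{lquad}
Let $V$ be a simple $\zeta$-module and let $b_{ji}\geq0$, possibly with $i=j$. Then
\[
\zeta_{ji}(w,z)\be_i(z)\be_j(w)=-\be_j(w)\be_i(z),\qquad
\bff_i(z)\bff_j(w)=-\zeta_{ji}(w,z)\bff_j(w)\bff_i(z).
\]
\end{lemma}
\begin{proof}
Write $\zeta=\zeta_{ji}(w,z)$, which is a polynomial, and $S=\zeta\,\be_i(z)\be_j(w)+\be_j(w)\be_i(z)$. By (M3),
\begin{multline*}
[f_l(c),S]=\delta_{li}\,c(z)\big(\zeta\,\psi_i(z)\be_j(w)-\be_j(w)\psi_i(z)\big)\\
+\delta_{lj}\,c(w)\big(\psi_j(w)\be_i(z)-\zeta\,\be_i(z)\psi_j(w)\big),
\end{multline*}
and both brackets vanish by (M2). Let $V^e$ be the common kernel of all the $e_l(c)$. It is nonzero, because $V$ has finitely many weights and the $\beta_l$ are linearly independent. By (M2) it is stable under the coefficients of the $\psi_l$. By (M2) and (M3), the subspace generated from $V^e$ by the $f_l(c)$ is a submodule, hence equals $V$. Since $S$ kills $V^e$, we get $S=0$. The second relation is proved in the same way, with $e$ and $f$ interchanged.
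\end{proof}

\section{Mutation of modules}\label{sec4}
In this section we prove the following proposition and deduce Theorem \ref{thmB} from it.

\begin{proposition}\label{pmut}
Let $\zeta$ be a kernel for $B$ such that its mutation $\zeta'$ at $k$ is a kernel for $B'$. For every $\zeta$-module $V$ there is a $\zeta'$-module $V'$, for the mutated seed, such that $\ch V'=\ch V$ in the ambient skew field.
\end{proposition}

We may assume that $V$ is simple. By Lemma \ref{lrescale} we may also assume that \eqref{Q} holds without a constant factor. We abbreviate $d=d_k$, $e=e_k$, $f=f_k$, $\psi=\psi_k$ and
\[
\varphi_j:=Q_j(z,w)^{\sigma_j}=\zeta_{jk}(w,z).
\]
By (M1), $\psi^{-1}$ is a Laurent polynomial. By (M2), $\psi$ commutes with $e$ and $f$.

\subsection{The space $V'$}
Make $V$ a superspace by giving each weight a parity, in such a way that adding any $\beta_i$ changes it. All operators below act on the super tensor product $V\otimes\F$. If $u\in V_{m,s}$ and $\omega\in\F$ has charge $C$ and energy $\En$, we give $u\otimes\omega$
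\begin{equation}\label{grading}
\text{the weight }\ \bar m:=m+C\beta_k\qquad\text{and the degree }\ s+d(\En+m_kC).
\end{equation}
Note that $\bar m_k=m_k$. For $a\in\CC[z]$ put
\[
\theta(a):=e(a)+\ep(a),\qquad\eta(a):=f(a)-\iota(\psi a).
\]
By (M3) and the case $i=j=k$ of Lemma \ref{lquad}, all of these operators anticommute with each other. By \eqref{CE}, $\theta(z^r)$ and $\eta(z^r)$ are homogeneous of weights $\beta_k$ and $-\beta_k$, and both have degree $d(2r+1+m_k)$. Define
\[
V':=\{u\in V\otimes\F\mid\theta(a)u=\eta(a)u=0\text{ for all }a\in\CC[z]\}.
\]
Let $V'_{m',s}$ be its part of degree $s$ and weight $\bar m$, where $m'=E\bar m$. A vector in this space contributes $v^sY^{\bar m}$ to the character.

\begin{lemma}\label{lchar}
The space $V'$ is finite dimensional and $\ch V'=\ch V$.
\end{lemma}
\begin{proof}
The operators $\theta$ and $\eta$ preserve $m_k$, so we fix $m_k=p$. The degrees on this part of $V\otimes\F$ are bounded above, and each degree has finite dimension. We write $[W]$ for the generating series of a graded subspace $W$, in $\Z[\Z^N]((v^{-1}))$, with $y$ standing for $\beta_k$.

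Attach to $\theta(z^r)$ the operator $\iota(z^{-r-1})$, and to $\eta(z^r)$ the operator $-\ep(\psi^{-1}z^{-r-1})$. Each attached operator has anticommutator $1$ with its partner and anticommutes with all the other $\theta(z^s)$ and $\eta(z^s)$. In general, if $\theta^2=0$ and $\{\theta,\xi\}=1$ on a space $W$, then $W=\ker\theta\oplus\xi\ker\theta$ and $\xi$ is injective on $\ker\theta$. Apply this to the conditions that define $V'$, one at a time. Only finitely many of them matter in a given degree, so
\[
[V\otimes\F]=[V']\prod_{r\geq0}\big(1+y^{-1}v^{-d(2r+1+p)}\big)\big(1+yv^{-d(2r+1+p)}\big).
\]
On the other hand, \eqref{grading} gives
\[
[V\otimes\F]=[V]\prod_{r\geq0}\big(1+y^{-1}v^{-d(2r+1+p)}\big)\big(1+yv^{-d(2r+1-p)}\big).
\]
Hence $[V']=P_p(y)[V]$ if $p\geq0$, and $[V]=P_{-p}(y)[V']$ if $p\leq0$. All coefficients are non-negative, so $V'$ is finite dimensional in both cases. Now \eqref{BZ} gives $\ch V'=\ch V$.
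\end{proof}

For $b\geq0$ put
\[
\Theta_b:=\theta(1)\theta(z)\cdots\theta(z^{b-1}),\qquad\Xi_b:=\eta(1)\eta(z)\cdots\eta(z^{b-1}).
\]

\begin{lemma}\label{lboson}
For $u\in V'$ and variables $t_1,\dots,t_b$,
\begin{align*}
\Theta_b\prod_c\Gamma(t_c)\prod_cG(t_c)^{-1}u&=\pm u,\\
\Xi_b\prod_c\Gamma(t_c)^{-1}\prod_cG(t_c)\,u&=\pm\prod_c\psi(t_c)\,u.
\end{align*}
The signs depend only on $b$.
\end{lemma}
\begin{proof}
Let $\Delta=\prod_{c<c'}(t_c-t_{c'})$. By \eqref{GGa} and \eqref{BF},
\[
\iota_{t_1}\cdots\iota_{t_b}=\Delta\prod_c\Gamma(t_c)\prod_cG(t_c)^{-1},\qquad
\ep_{t_1}\cdots\ep_{t_b}=\Delta\prod_c\Gamma(t_c)^{-1}\prod_cG(t_c).
\]
We have $\{\theta(z^r),\iota_t\}=t^r$ and $\{\eta(z^r),\ep_t\}=-t^r\psi(t)$. Moving the $\theta$'s or $\eta$'s to the right, where they kill $u$, produces a Vandermonde determinant:
\[
\Theta_b\,\iota_{t_1}\cdots\iota_{t_b}u=\pm\Delta u,\qquad
\Xi_b\,\ep_{t_1}\cdots\ep_{t_b}u=\pm\Delta\prod_c\psi(t_c)u.
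\]
In each degree these are identities between Laurent polynomials in the $t_c$, so $\Delta$ can be cancelled.
\end{proof}

\subsection{The operators on $V'$}
For $j\neq k$, substitute the roots $t_{j,c}=t_{j,c}(w)$ from \eqref{Q} and put
\[
\Gamma_j(w):=\prod_c\Gamma(t_{j,c}),\qquad G_j(w):=\prod_cG(t_{j,c}),\qquad N_j(w):=\prod_c\psi(t_{j,c}).
\]
These are symmetric in the roots, so only integer powers of $w$ occur. The series $\Gamma_j^{\pm1}$ are power series in $w$, while $G_j^{\pm1}$ and $N_j$ send each vector to a Laurent polynomial. Set
\[
\bg_j(w):=\be_j(w)\Gamma_j(w)^{\sigma_j},\qquad\psi_j^\flat(w):=\psi_j(w)G_j(w)^{\sigma_j}.
\]
The parity of $\bg_j$ is $1+n_j$. Write $\kappa_j=(-1)^{1+n_j}$.

For $j\neq k$, Lemma \ref{lquad} and (M2) give
\begin{align*}
e(Q_ja)\be_j&=-\be_je(a),& f(a)\bff_j&=-\bff_jf(Q_ja)&&\text{if }\sigma_j=1,\\
e(a)\be_j&=-\be_je(Q_ja),& f(Q_ja)\bff_j&=-\bff_jf(a)&&\text{if }\sigma_j=-1,\\
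\psi\be_j&=\varphi_j^{-1}\be_j\psi,&\psi\bff_j&=\varphi_j\bff_j\psi.
\end{align*}
By \eqref{Ga}, $\ep(a)\bg_j=\kappa_j\bg_j\ep(\varphi_j^{-1}a)$ and $\iota(a)\bg_j=\kappa_j\bg_j\iota(\varphi_ja)$. Together with (M3), these yield the following for $a\in\CC[z]$:
\begin{align}
\eta(a)\bg_j&=\kappa_j\bg_j\eta(a),&\theta(a)\bff_j&=-\bff_j\theta(a),\label{c0}\\
\theta(Q_ja)\bg_j&=\kappa_j\bg_j\theta(a),&\eta(a)\bff_j&=-\bff_j\eta(Q_ja)&&\text{if }\sigma_j=1,\label{c+}\\
\theta(a)\bg_j&=\kappa_j\bg_j\theta(Q_ja),&\eta(Q_ja)\bff_j&=-\bff_j\eta(a)&&\text{if }\sigma_j=-1.\label{c-}
\end{align}
By (M2) and \eqref{G}, with $\varphi_j^{\pm1}$ now expanded in powers of $z$,
\begin{equation}\label{cpsi}
\psi_j^\flat\,\theta(a)=\theta(\varphi_ja)\psi_j^\flat,\qquad\psi_j^\flat\,\eta(a)=\eta(\varphi_j^{-1}a)\psi_j^\flat.
\end{equation}

We define the new operators by
\begin{align*}
e'_k(a)&:=\iota(a),& f'_k(a)&:=\ep(\psi^{-1}a),&\psi'_k&:=\psi^{-1},\\
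\be'_j&:=\Theta_{n_j}\bg_j,&\bff'_j&:=\bff_j,&\psi'_j&:=\pm\psi_j^\flat&&\text{if }\sigma_j=1,\\
\be'_j&:=\bg_j,&\bff'_j&:=\Xi_{n_j}\bff_j,&\psi'_j&:=\pm N_j\psi_j^\flat&&\text{if }\sigma_j=-1.
\end{align*}
The constant signs are chosen in the proof of Lemma \ref{lM3}.

\begin{lemma}\label{lM1}
These operators preserve $V'$ and satisfy {\rm(M1)} for the mutated seed.
\end{lemma}
\begin{proof}
The operators $e'_k(a)$ and $f'_k(a)$ anticommute with all $\theta(b)$ and $\eta(b)$, since $\Res ab=0$. The $\psi'_j$ preserve $V'$ by \eqref{cpsi}, and because $\psi$ commutes with $\theta$ and $\eta$.

Let $\sigma_j=1$ and $u\in V'$. By \eqref{c0} and \eqref{c+}, $\bff_ju$ has coefficients in $V'$, and $\bg_ju$ is killed by all $\eta(a)$ and $\theta(Q_ja)$. Every polynomial in $z$ is congruent modulo $Q_j$ to a $\CC[w]$-combination of $1,z,\dots,z^{n_j-1}$, and $\theta(z^r)\Theta_{n_j}=0$ for $r<n_j$. Hence $\Theta_{n_j}\bg_ju$ has coefficients in $V'$. For $\sigma_j=-1$ use \eqref{c-} in the same way.

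The assertions of (M1) for the index $k$ follow from \eqref{CE}, \eqref{grading} and $m'_k=-m_k$. Let $j\neq k$, and consider a vector $u\otimes\omega$ as in \eqref{grading}. Then
\begin{equation}\label{m'}
m'_j=m_j+Cb_{jk}+[-b_{jk}]_+m_k.
\end{equation}
The product of the $t_{j,c}$ is a nonzero multiple of $w^{|b_{jk}|}$. So $\psi'_j(w)$ begins with an invertible operator times $w^{m'_j}$, and its other coefficients have the required degrees. The coefficients of all the $\psi'_i$ commute, since those of the $\psi_i$ and $G_i$ do.

The operators $\be'_j$ and $\bff'_j$ change $\bar m$ by $\pm(\beta_j+[b_{kj}]_+\beta_k)$, in agreement with \eqref{beta}. It remains to compute their degrees. The coefficient of $w^r$ in $\Gamma_j^{\pm1}$ has degree $2d_jr$ less than the constant term $U^{\pm n_j}$. So $e'_j(w^r)$ is homogeneous on $u\otimes\omega$, and we may compute its degree from that constant term. Each of $e'_j(w^r)$ and $f'_j(w^r)$ has degree $d_j(2r+1+m_j)$ plus $d$ times the total in the following table, where $b=n_j$.
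\[
\begin{array}{l|c|c|c|c}
&\text{change of }\En&\text{change of }m_kC&\Theta_b\text{ or }\Xi_b&\text{total}\\\hline
\be'_j,\ \sigma_j=1&2bC-b^2&b^2-bC-bm_k&bm_k&bC\\
\bff'_j,\ \sigma_j=1&0&bC&&bC\\
\be'_j,\ \sigma_j=-1&-2bC-b^2&b^2+bC+bm_k&&b(m_k-C)\\
\bff'_j,\ \sigma_j=-1&0&-bC&bm_k&b(m_k-C)
\end{array}
\]
Here $\Theta_b$ and $\Xi_b$ act after $m_k$ has been lowered by $b$, and $\sum_{r<b}(2r+1+m_k-b)=bm_k$. Since $db=d_j|b_{jk}|$, \eqref{m'} shows that the degree is $d_j(2r+1+m'_j)$ in all four cases.
\end{proof}

\subsection{The relations on $V'$}
Put $p_j:=1+n_j$ if $\sigma_j=-1$, and $p_j:=1$ if $\sigma_j=1$ or $j=k$. Both $e'_j$ and $f'_j$ have parity $p_j$.

\begin{lemma}\label{lM3}
For a suitable choice of the signs in $\psi'_j$, the following holds on $V'$:
\[
e'_i(a)f'_j(b)-(-1)^{p_ip_j}f'_j(b)e'_i(a)=\delta_{ij}\Res ab\psi'_i.
\]
\end{lemma}
\begin{proof}
For $i=j=k$ this is the relation between $\iota$ and $\ep$. For $j\neq k$, the operator $\iota(a)$ anticommutes with $\bff_j$ and with all $\eta$. The operator $\ep(\psi^{-1}a)$ anticommutes with all $\theta$. It supercommutes with $\bg_j$, because the factors $\varphi_j$ and $\varphi_j^{-1}$ coming from $\psi^{-1}$ and from $\ep$ cancel. This covers the cases with $k\in\{i,j\}$.

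Let $i,j\neq k$. The factors of $\be'_i$ are $\theta$'s, $\be_i$ and $\Gamma_i^{\sigma_i}$. The factors of $\bff'_j$ are $\eta$'s and $\bff_j$. By \eqref{c0}, the $\theta$'s supercommute with $\bff'_j$ and the $\eta$'s supercommute with $\be'_i$. Also $\Gamma_i^{\sigma_i}$ supercommutes with $\bff_j$. By (M3), the supercommutator of $\be'_i(w)$ and $f'_j(b)$ therefore vanishes for $i\neq j$. For $i=j$ it is, up to a constant sign, the part with negative powers of $w$ of
\[
b(w)\,\Theta_{n_j}\Gamma_j\psi_j=b(w)\,\Theta_{n_j}\Gamma_jG_j^{-1}\psi_j^\flat\qquad\text{if }\sigma_j=1,
\]
and of
\[
b(w)\,\Xi_{n_j}\Gamma_j^{-1}\psi_j=b(w)\,\Xi_{n_j}\Gamma_j^{-1}G_j\psi_j^\flat\qquad\text{if }\sigma_j=-1.
\]
Since $\psi_j^\flat$ preserves $V'$, Lemma \ref{lboson} applies with $t_c=t_{j,c}(w)$. On $V'$ the two expressions equal $\pm b(w)\psi_j^\flat$ and $\pm b(w)N_j\psi_j^\flat$.
\end{proof}

\begin{lemma}\label{lM2}
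Condition {\rm(M2)} holds on $V'$ for the functions $\lambda_{ij}\zeta'_{ij}$, where $\lambda_{ij}=(-1)^{n_in_j}$ if $\sigma_i=\sigma_j=-1$, and $\lambda_{ij}=1$ otherwise.
\end{lemma}
\begin{proof}
For $i=k$ the claim holds because $\psi$ commutes with $\theta$, $\eta$ and all operators on $\F$. For $j=k$ and $i\neq k$ it follows from \eqref{G}.

Let $i,j\neq k$, possibly with $i=j$. Write $\zeta_{ij}=\zeta_{ij}(x,w)$, $R_{ij}=R_{ij}(x,w)$ and $R_{ji}=R_{ji}(w,x)$, and expand in powers of $w$. By (M2) and \eqref{GGa},
\[
\psi_i^\flat(x)\bg_j(w)=\zeta_{ij}R_{ij}^{-\sigma_i\sigma_j}\bg_j(w)\psi_i^\flat(x),\qquad
\psi_i^\flat(x)\bff_j(w)=\zeta_{ij}^{-1}\bff_j(w)\psi_i^\flat(x).
\]
By \eqref{cpsi}, moving $\psi_i^\flat(x)$ past $\Theta_{n_j}$ replaces each $\theta(z^r)$ by $\theta(Q_i(z,x)^{\sigma_i}z^r)$. The resulting product is applied to a series that is killed by all $\theta(Q_ja)$. As the $\theta$'s anticommute, the product acts there as $\Theta_{n_j}$ times the determinant of multiplication by $Q_i^{\sigma_i}$ on the polynomials in $z$ modulo $Q_j$. This determinant is $R_{ij}^{\sigma_i}$. In the same way, moving $\psi_i^\flat(x)$ past $\Xi_{n_j}$ contributes $R_{ij}^{-\sigma_i}$.

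Altogether, on $V'$, moving $\psi_i^\flat(x)$ past $\be'_j(w)$ gives the factor
\[
\zeta_{ij}\quad\text{if }\sigma_j=1,\qquad\qquad\zeta_{ij}R_{ij}^{\sigma_i}\quad\text{if }\sigma_j=-1.
\]
Moving $N_i(x)$ past $\be'_j(w)$ gives $\prod_cQ_j(t_{i,c}(x),w)^{-\sigma_j}=R_{ji}^{-\sigma_j}$. For $\bff'_j(w)$ one gets the inverses of these factors. For $(\sigma_i,\sigma_j)=(1,1)$, $(1,-1)$, $(-1,1)$, $(-1,-1)$, the factor for $\psi'_i$ and $\be'_j$ is therefore
\[
\zeta_{ij},\qquad\zeta_{ij}R_{ij},\qquad\zeta_{ij}R_{ji}^{-1},\qquad\zeta_{ij}R_{ij}^{-1}R_{ji}=(-1)^{n_in_j}\zeta_{ij}.
\]
Comparing with \eqref{zeta'} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pmut}]
By Lemmas \ref{lchar} and \ref{lM1}--\ref{lM2}, the space $V'$ satisfies the hypotheses of Lemma \ref{lrescale} for $\zeta'$, with $c_{ij}=-(-1)^{p_ip_j}$. Indeed, $c_{ii}$ and $\lambda_{ii}$ both equal $(-1)^{n_i}$ if $\sigma_i=-1$, and both equal $1$ otherwise. So $V'$ is a $\zeta'$-module, and $\ch V'=\ch V$ by Lemma \ref{lchar}.
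\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Let $X^m$ be a cluster monomial of $\Sigma_0$, and let $\zeta$ be the kernel of the given splitting. Take $V=V_{m,0}=\CC$ with $e_i=f_i=0$ and $\psi_i(z)=z^{m_i}$. Since $m_i\geq0$ for $i\leq n$, (M3) holds. Thus $V$ is a $\zeta$-module with character $X^m$. By Lemma \ref{lsplit}, Proposition \ref{pmut} applies at each of the $l$ mutations. Hence $X^m$ is the character of a module for the seed $\Sigma_l$, and its coefficients in that seed are graded dimensions. \qed

\section{Coherent splittings for almost all matrices}\label{sec5}
In this section we construct splittings that are close to constant functions and show that they stay coherent.

\subsection{Proof of Theorem \ref{thmA}}\label{5.1}
We first control the growth of the exchange matrices. A sequence of mutations is \emph{reduced} if consecutive indices in it are distinct.

\begin{lemma}\label{lfork}
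Start from a matrix that satisfies {\rm(i)} and {\rm(ii)}, and apply a nonempty reduced sequence of mutations ending in $r$. The resulting matrix $(b_{ij})$ has the following properties.
\begin{enumerate}
\item[(a)] $d_i|b_{ij}|\geq3L$ for all $i\neq j$.
\item[(b)] If $i\to k\to j\to i$ and $k\neq r$, then $b_{ik}b_{kj}\geq3|b_{ij}|$.
\item[(c)] If $i\to r\to j$, then $j\to i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be either the initial matrix or a matrix with (a)--(c). Mutate it at $s$, where $s\neq r$ in the second case. We verify (a)--(c) for $B'$ and $s$.

By (a), all off-diagonal entries of $B$ have absolute value at least $3$. So the indices other than $s$ split into $I=\{i\mid i\to s\}$ and $O=\{j\mid s\to j\}$, with arrows taken in $B$. Entries within $I$ or within $O$ do not change. For $i\in I$ and $j\in O$, we have $b'_{ij}=b_{ij}+b_{is}b_{sj}$, so (b) gives
\begin{equation}\label{grow}
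b'_{ij}\geq\tfrac23b_{is}b_{sj},\qquad b'_{ij}\geq|b_{ij}|.
\end{equation}
This proves (a) and (c) for $B'$.

An oriented triangle of $B'$ through $s$ has the form $s\to i\to j\to s$ with $i\in I$, $j\in O$. By \eqref{grow},
\[
b'_{si}b'_{ij}\geq\tfrac23|b_{si}|b_{is}b_{sj}\geq6|b'_{sj}|,\qquad
b'_{ij}b'_{js}\geq\tfrac23b_{is}b_{sj}|b_{js}|\geq6|b'_{is}|.
\]
These are the required inequalities at $i$ and $j$.

In $B'$ all arrows between $I$ and $O$ point from $I$ to $O$. So any other oriented triangle lies in $I$ or in $O$, and has the same entries as in $B$. It suffices to show that it cannot be of the form $i\to r\to j\to i$. If $r\in O$, then $s\to r\to j$ in $B$, so $j\in I$ by (c). If $r\in I$, then $i\to r\to s$ in $B$, so $i\in O$ by (c). Both cases are contradictory, and (b) follows.
\end{proof}

Write $\bar a$ for the average of a function $a$ on $\mu_L$. For a splitting, $\bar a_{ij}=d_ib_{ij}/L$. Call a splitting \emph{balanced} if
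\[
|a_{ij}(\xi)-\bar a_{ij}|\leq\tfrac13|\bar a_{ij}|\qquad\text{for all }i,j,\xi.
\]
Balanced splittings are coherent.

\begin{lemma}\label{lbal}
A matrix that satisfies {\rm(i)} and {\rm(ii)} has a splitting that stays balanced under every sequence of mutations.
\end{lemma}
\begin{proof}
For $i<j$, the integer $d_ib_{ij}=-d_jb_{ji}$ is a multiple of $\ell=\lcm(d_i,d_j)$. So there is a function $a_{ij}$ with sum $d_ib_{ij}$ that is constant on the cosets of $\mu_\ell$ and takes only the values $\lfloor d_ib_{ij}/L\rfloor$ and $\lceil d_ib_{ij}/L\rceil$. These functions determine a splitting, which is balanced by (i).

Mutation of splittings is involutive, so it suffices to argue by induction along a reduced sequence. Suppose that the current splitting is balanced and the next mutation is at $s$. We only have to check the pairs with $i\to s\to j$. Put $A=d_s^{-1}a_{is}*a_{sj}$, so that $a'_{ij}=a_{ij}+A$. Then
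\[
\bar A=\frac{L}{d_s}\bar a_{is}\bar a_{sj}=\frac{d_ib_{is}b_{sj}}{L},\qquad
A-\bar A=d_s^{-1}(a_{is}-\bar a_{is})*(a_{sj}-\bar a_{sj}).
\]
The second identity holds because a function of average zero has zero convolution with a constant. Hence $|A-\bar A|\leq\bar A/9$, and
\[
|a'_{ij}-\bar a'_{ij}|\leq\tfrac19\bar A+\tfrac13|\bar a_{ij}|.
\]
If $b_{ij}>0$, the right side is at most $\frac13(\bar A+\bar a_{ij})=\frac13\bar a'_{ij}$. If $b_{ij}<0$, then $|\bar a_{ij}|\leq\bar A/3$ by (ii) or by Lemma \ref{lfork}(b). In that case the right side is at most
\[
\tfrac29\bar A\leq\tfrac13\big(\bar A-|\bar a_{ij}|\big)=\tfrac13\bar a'_{ij}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Given two seeds, mutate from the initial seed to the first and from there to the second. By Lemma \ref{lbal} the splitting stays coherent all the way. So Theorem \ref{thmB} applies to the path between the two seeds.

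For the second assertion, note that the integer matrices with $DB$ skew-symmetric are parametrized by the independent integers
\begin{equation}\label{param}
c_{ij}:=d_ib_{ij}/\lcm(d_i,d_j),\qquad i<j.
\end{equation}
The bound $\max|b_{ij}|\leq h$ confines each $c_{ij}$ to a symmetric interval of length proportional to $h$. Condition (i) fails for a proportion $O(h^{-1})$ of the matrices. If (ii) fails, then $|b_{ik}b_{kj}|<3h$ for some distinct $i,j,k$. There are $O(h\log h)$ pairs of integers in $[-h,h]$ with this property, so (ii) fails for a proportion $O(h^{-1}\log h)$.
\end{proof}

The proof of Lemma \ref{lfork} also justifies Remark (1) in the introduction. Along a reduced sequence, a mutation with $I$ and $O$ both nonempty creates an oriented triangle. A mutation at a source or sink preserves all oriented triangles. Finally, an orientation of the complete graph is acyclic exactly when it has no oriented triangle, and $n!$ of the orientations are acyclic.

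\subsection{Matrices with prescribed zeros}
Fix $D$ and a nonempty set $S$ of pairs $i<j$. By \eqref{param}, identify $\Z^S$ with the set of exchange matrices that have $b_{ij}=0$ for all pairs $i<j$ outside $S$.

\begin{theorem}\label{sparse}
For every $l$ there is a nonzero polynomial $F$ on $\Z^S$ with the following property. If $F(B)\neq0$, then for any two seeds within $l$ mutations of the initial one, the quantum cluster monomials of the first have coefficients in $\Z_{\geq0}[q^{\pm1/2}]$ in the second.
\end{theorem}
\begin{proof}
For $i<j$ let $\ell=\lcm(d_i,d_j)$ and write $d_ib_{ij}=Lu+\ell r$ with integers $u$ and $0\leq r<L/\ell$. Let $a_{ij}$ equal $u+r$ on $\mu_\ell$ and $u$ elsewhere. These functions determine a splitting with $a_{ji}=-a_{ij}$. For a character $\chi$ of $\mu_L$ put $\hat a_{ij}(\chi)=\sum_\xi a_{ij}(\xi)\chi(\xi)$. Each $\hat a(\chi)$ is a skew-symmetric matrix supported on $S$. We have $\hat a(1)=DB$, while $|\hat a_{ij}(\chi)|\leq L$ for $\chi\neq1$.

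Fix a sequence of at most $l$ mutations, and the signs of the entries of all exchange matrices along it. There are finitely many such choices. Let $\tilde a$ be the resulting splitting and $(\tilde b_{ij})$ the resulting matrix. The Fourier transform turns convolutions into products. So there are polynomials $p_{ij}$ without constant term, on the space of skew-symmetric matrices supported on $S$, such that
\[
\tilde a_{ij}(\xi)=\frac1L\sum_\chi p_{ij}\big(\hat a(\chi)\big)\chi(\xi)^{-1},\qquad p_{ij}(DB)=d_i\tilde b_{ij}.
\]
The terms $p_{ij}(\hat a(\chi))$ with $\chi\neq1$ have total absolute value at most some $K$ that is independent of $B$.

If $p_{ij}$ is the zero polynomial, then $\tilde a_{ij}=0$. If $|p_{ij}(DB)|>K$, then all values of $\tilde a_{ij}$ have the sign of $\tilde b_{ij}$. So coherence can fail only if some nonconstant $p_{ij}$ takes an integer value $c\in[-K,K]$ at $DB$. Let $F$ be the product of the polynomials $p_{ij}(DB)-c$ over all these cases and all the choices above. The assertion now follows from Theorem \ref{thmB}.
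\end{proof}

\begin{example}\label{ex}
The following matrix is of the kind that Labardini-Fragoso and Zelevinsky \cite{LZ} used to show that unfoldings need not exist. Let
\[
D=\operatorname{diag}(1,2,1,3),\qquad
B=\begin{pmatrix}0&2&0&-3\\-1&0&1&0\\0&-2&0&3\\1&0&-1&0\end{pmatrix}.
\]
Take any coherent splitting. Then $a_{13}=0$, the functions $a_{12},a_{23}$ are indicator functions of cosets of $\mu_2$ in $\mu_6$, and $a_{34},a_{41}$ are indicator functions of cosets of $\mu_3$. After mutation at $2$ and $4$, the function $a_{13}$ is the indicator function of a coset of $\mu_2$ minus that of a coset of $\mu_3$. The two cosets meet in exactly one point, so this function takes both signs. Hence the full conjecture does not follow from Theorem \ref{thmB} alone.
\end{example}

\end{document}
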